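\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Hull}{\mathrm{Hull}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]

\begin{document}
\title{Conjugacy in the Torelli Group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve the conjugacy problem in the Torelli group $\T$ of a closed surface of genus at least three. First, using the additivity of disjointly supported mapping classes on homology, we show that the symplectic matrices met along a hierarchy path to an element of $\T$ are polynomially bounded in terms of its word length in $\T$. Second, we prove that $\T$ has polynomial conjugator length, although it is exponentially distorted in the mapping class group. A polynomial bound also holds for conjugation by any fixed term of the Johnson filtration, and all of these conjugacy problems lie in NP.
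\end{abstract}

\section{Introduction}

This section fixes conventions and collects the known facts needed for the main results, Theorem~3.2 and Corollary~3.1.

\subsection{Surfaces}

Fix a closed, connected, oriented surface $S$ of genus $g\geq 3$, and a finite symmetric generating set for its mapping class group $\M$. Write $|x|$ for word length, $d(x,y)=|x^{-1}y|$, and $D_\gamma$ for the Dehn twist about a curve $\gamma$. The action on $H_1(S;\Z)$ gives a surjection $\rho\colon\M\to\Sp_{2g}(\Z)$. We write $\|x\|$ for the operator norm of $\rho(x)$ in a symplectic basis, so that $\|xy\|\leq\|x\|\,\|y\|$ and $\|x^{-1}\|=\|x\|$.

The \emph{Torelli group} is $\T=\ker\rho$. It is finitely generated \cite{J83}, and $|f|_\T$ denotes word length in a fixed finite generating set of $\T$. The $k$th term $\J_k$ of the \emph{Johnson filtration} is the kernel of the outer action of $\M$ on the largest $k$-step nilpotent quotient of $\pi_1(S)$. Thus $\J_1=\T$, and $\J_2$ is the Johnson kernel.

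Curves and subsurfaces are essential and are considered up to isotopy. A \emph{domain} is a connected subsurface other than a pair of pants. Annuli and $S$ itself are allowed, and the boundary of an annulus is identified with its core. A multicurve \emph{cuts} a domain $Z$ if one of its curves cannot be isotoped off $Z$. A domain $Z$ is \emph{nested} in $Y$ if $Z\subset Y$ and $\partial Z$ cuts $Y$. Two distinct domains are disjoint exactly when neither is cut by the boundary of the other.

A \emph{region} $R$ is a finite, possibly empty, union of disjoint domains, and $\M(R)\leq\M$ is the group of mapping classes supported in $R$. A domain not cut by $\partial R$ is \emph{inside} $R$ if it can be isotoped into $R$, and is \emph{outside} $R$ otherwise. In particular, the annuli about the curves of $\partial R$ are inside $R$. A finite family of domains \emph{fills} the smallest region containing all its members. If each member of one family is disjoint from each member of another, then the two families fill disjoint regions.

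\subsection{Subsurface Projections}

Our terminology is that of \cite{MM2}. Each domain $Y$ has a curve graph $\C(Y)$, and a projection $\pi_Y$ defined on complete markings and on multicurves that cut $Y$. Fix a complete marking $\mu$ and put $\pi_Y(x)=\pi_Y(x\mu)$ for $x\in\M$. The diameter of the union of two projections is written $d_Y(\cdot,\cdot)$, and $d_{aY}(ax,ay)=d_Y(x,y)$ for all $a\in\M$.

Let $[x,y]_Y$ be the union of the geodesics from $\pi_Y(x)$ to $\pi_Y(y)$, and set
\[
\Hull_E(x,y)=\{p\in\M : \pi_Y(p)\text{ lies within $E$ of $[x,y]_Y$ for every $Y$}\}.
\]
We say that $x$ is \emph{$E$-adapted} to a multicurve $\sigma$ if $d_Z(x,\sigma)\leq E$ for every domain $Z$ cut by $\sigma$. The following standard facts hold for some constant $B$, which we fix. We abbreviate $\Hull_B$ to $\Hull$.

\begin{itemize}
\item[(F1)] Each $\C(Y)$ is $B$-hyperbolic, projections have diameter at most $B$, and $d_Y(x,y)\leq B\,d(x,y)+B$ \cite{MM1,MM2}.

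\item[(F2)] For each $K\geq B$, the sum of those numbers $d_Y(x,y)$ that are at least $K$ agrees with $d(x,y)$ up to additive and multiplicative constants depending on $K$ \cite[Theorem 6.12]{MM2}. So a uniform bound on all the $d_Y(x,y)$ gives a bound on $d(x,y)$.

\item[(F3)] If $d_Y(x,y)>B$ and $\partial Y$ cuts $Z$, then $\pi_Z(\partial Y)$ lies within $B$ of $[x,y]_Z$. For $Y$ nested in $Z$ this is the bounded geodesic image theorem \cite[Theorem 3.1]{MM2}. Otherwise it follows from Behrstock's inequality \cite[Theorem 4.3]{Be}.

\item[(F4)] Any $x,y$ are joined in the Cayley graph by a path of length at most $B\,d(x,y)$ with vertices in $\Hull(x,y)$, namely a hierarchy path \cite[Section 6]{MM2}.

\item[(F5)] Any $x,y,z$ have a \emph{centroid} $m(x,y,z)\in\Hull(x,y)\cap\Hull(y,z)\cap\Hull(x,z)$ \cite{BM}.

\item[(F6)] If $Z$ is outside $R$, then $\M(R)$ moves each vertex of $\C(Z)$ by at most $B$. In the graph of the annulus about $\gamma$, the orbits of $D_\gamma$ are $B$-dense and $D_\gamma^j$ moves each vertex by at least $|j|-B$. If $h$ is pseudo-Anosov on $Y$, then $h^j$ moves each vertex of $\C(Y)$ by at least $|j|/B$ \cite{MM1,MM2}.

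\item[(F7)] For each $E$, the identity is $E$-adapted to only finitely many multicurves. Indeed, each of them lies in the base of a marking at bounded distance from $\mu$ \cite[Proposition 3.1]{BKMM}.

\item[(F8)] If $Y$ is not an annulus and $x,y\in\M$, then some $a\in\M(Y)$ has $d_Z(ax,y)\leq B$ for $Z=Y$ and for all $Z$ nested in $Y$. Indeed, $x\mu$ and $y\mu$ project to markings of $Y$ \cite[Section 2]{BKMM}, and $\M(Y)$ acts cocompactly on the marking graph of $Y$.
\end{itemize}

\subsection{Estimates}

Constants may depend on the choices above and on parameters that a statement declares fixed, but on nothing else. The words \emph{bounded} and \emph{near} and the symbol $O(\cdot)$ refer to such constants. For nonnegative quantities, $a\preceq b$ means that $a\leq(b+2)^C$ for a constant $C$.

In a hyperbolic graph, any two points that are near all three sides of a geodesic triangle are near each other. Consequently, a point near $[x,y]_Y$, $[y,z]_Y$ and $[x,z]_Y$ is near $\pi_Y(m(x,y,z))$.

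\section{Hulls and Their Homology Matrices}

Define the \emph{cost} of a word $s_1\cdots s_\ell$ in the generators of $\M$ to be
\[
\max\{\,2,\ \ell,\ \|s_1\|,\ \|s_1s_2\|,\ \dots,\ \|s_1\cdots s_\ell\|\,\},
\]
and let $\kappa(x)$ be the least cost of a word representing $x$. Concatenating and reversing words gives
\begin{equation}\label{cost}
\kappa(xy)\leq\kappa(x)\kappa(y),\qquad \kappa(x^{-1})\leq\kappa(x)^2.
\end{equation}
The goal of this section is Theorem~2.1, which bounds the cost of the points of a hull. The only homological input is the following identity. If $a_1$ and $a_2$ are supported in disjoint regions $R_1$ and $R_2$, then every class in the image of $\rho(a_2)-I$ is carried by $R_2$, and so is fixed by $a_1$. Hence
\begin{equation}\label{add}
\rho(a_1a_2)=\rho(a_1)+\rho(a_2)-I.
\end{equation}
The first two lemmas produce mapping classes with prescribed support.

\begin{lemma}
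Fix $E$. Suppose that $x$ and $y$ are $E$-adapted to the boundary of a region $R$, and that $d_Z(x,y)\leq E$ for all $Z$ outside $R$. Then $d(ax,y)$ is bounded for some $a\in\M(R)$.
\end{lemma}

\begin{proof}
Apply (F8) to each nonannular component of $R$, and take the product of the resulting elements. By (F6), we can multiply this product by twists about the curves of $\partial R$ to get $a\in\M(R)$ with $d_Z(ax,y)$ bounded for every $Z$ inside $R$. If $Z$ is outside $R$, then $d_Z(ax,x)$ is bounded by (F6), and hence so is $d_Z(ax,y)$. If $\partial R$ cuts $Z$, then
\[
d_Z(ax,\partial R)=d_{a^{-1}Z}(x,\partial R)\leq E,
\]
so $d_Z(ax,y)\leq 2E$. Now apply (F2).
\end{proof}

\begin{lemma}
Fix $K>B$. Given $x,y\in\M$, let $R$ be the region filled by the family $\Y=\{Y: d_Y(x,y)\geq K\}$. Then $d(ax,y)$ is bounded for some $a\in\M(R)$.
\end{lemma}

\begin{proof}
The family is finite by (F2), and $d_Z(x,y)<K$ whenever $Z$ is not inside $R$. Suppose $\partial R$ cuts $Z$. Then $Z$ lies in no member of $\Y$ and is not disjoint from all of them, so $\partial Y$ cuts $Z$ for some $Y\in\Y$. By (F3), $\pi_Z(\partial Y)$ is near $[x,y]_Z$, a set of bounded diameter. Since $\partial Y\cup\partial R$ is a multicurve, both $d_Z(x,\partial R)$ and $d_Z(y,\partial R)$ are bounded. Thus Lemma~2.1 applies.
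\end{proof}

Hulls are finite by (F2), so we may define
\[
\Phi(x,y)=\max\{\|p\| : p\in\Hull(x,y)\}.
\]
The next proof uses the principle that the two directions of a coarse rectangle in $\M$ come from disjoint subsurfaces; compare Bowditch \cite{Bo}.

\begin{lemma}
There is a constant $C$ such that, for all $x,y,z\in\M$,
\[
\Phi(x,z)\leq C\max\{\Phi(x,y),\Phi(y,z)\}.
\]
\end{lemma}

\begin{proof}
Let $p\in\Hull(x,z)$, and put
\[
o=m(x,y,z),\qquad p_1=m(x,y,p),\qquad p_2=m(y,z,p).
\]
Then $o,p_1\in\Hull(x,y)$ and $p_2\in\Hull(y,z)$. In each $\C(Y)$, the set $\pi_Y(p)$ is near $[x,o]_Y$ or near $[o,z]_Y$. In the first case, $\pi_Y(p)$ is near all sides of the triangle on $x,y,p$, and $\pi_Y(o)$ is near all sides of the triangle on $y,z,p$. The second case is symmetric. So, for a constant $E$, every domain $Y$ has at least one of two types:
\begin{itemize}
\item[] \emph{Type 1}: \ $d_Y(p,p_1)\leq E$ and $d_Y(o,p_2)\leq E$.
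\item[] \emph{Type 2}: \ $d_Y(p,p_2)\leq E$ and $d_Y(o,p_1)\leq E$.
\end{itemize}
Let $K=10(E+B)$ and $\Y_i=\{Y:d_Y(o,p_i)\geq K\}$. A member of $\Y_i$ has type $i$ and does not have the other type.

We claim that any $Y\in\Y_1$ and $Z\in\Y_2$ are disjoint. They are distinct. Suppose $\partial Y$ cuts $Z$. Both $d_Y(o,p_1)$ and $d_Y(p_2,p)$ are at least $K-2E>B$. By (F3), $\pi_Z(\partial Y)$ is within $B$ of both $[o,p_1]_Z$ and $[p_2,p]_Z$. Each of these two sets has diameter at most $3E$, because $Z$ has type 2. This gives $d_Z(o,p_2)<K$, a contradiction. By symmetry $\partial Z$ does not cut $Y$, and the claim follows.

Thus $\Y_1$ and $\Y_2$ fill disjoint regions $R_1$ and $R_2$. Lemma~2.2 supplies $a_i\in\M(R_i)$ with $d(a_io,p_i)$ bounded. Let $Z$ have type 1. Since $a_1$ fixes every member of $\Y_2$ and $Z\notin\Y_2$, we have $a_1^{-1}Z\notin\Y_2$. Therefore
\[
d_Z(a_1a_2o,a_1o)=d_{a_1^{-1}Z}(a_2o,o)\leq K+O(1).
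\]
As $d_Z(a_1o,p_1)$ and $d_Z(p_1,p)$ are bounded, so is $d_Z(a_1a_2o,p)$. The same holds for type 2, because $a_1$ and $a_2$ commute. By (F2), $d(a_1a_2o,p)$ is bounded.

Finally, \eqref{add} gives
\[
\rho(a_1a_2o)=\rho(a_1o)+\rho(a_2o)-\rho(o).
\]
Elements at bounded distance have norms in bounded ratio. Hence $\|p\|=O(\|p_1\|+\|p_2\|+\|o\|)$.
\end{proof}

\begin{theorem}
Fix $E$. If $p\in\Hull_E(x,y)$, then $\kappa(x^{-1}p)\preceq\kappa(x^{-1}y)$.
\end{theorem}

\begin{proof}
Hulls are equivariant, so we may take $x=1$. Let $1=y_0,y_1,\dots,y_\ell=y$ be the prefixes of a word of least cost for $y$; if $y=1$, use $y_0=y_1=1$. By (F1) and (F2), $\Hull(y_{i-1},y_i)$ lies at bounded distance from $y_i$, so $\Phi(y_{i-1},y_i)=O(\kappa(y))$. We bisect repeatedly, as in the classical proof that a geodesic in a hyperbolic space stays logarithmically close to any path with the same ends. Lemma~2.3 yields
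\[
\Phi(1,y)\leq C^{\lceil\log_2\ell\rceil}\max_i\Phi(y_{i-1},y_i)\preceq\kappa(y).
\]

For every $Y$ we have $d_Y(1,p)\leq d_Y(1,y)+O(1)$. So $|p|=O(|y|+1)$, by (F2) with two different thresholds. By (F4), there is a path from $1$ to $p$ of length $O(|y|+1)$ in $\Hull(1,p)$. If $q$ is a vertex of this path, then hyperbolicity puts $\pi_Y(q)$ near $[1,y]_Y$ for all $Y$. By (F2), $q$ is therefore near $m(1,y,q)$, which lies in $\Hull(1,y)$. Thus $\|q\|=O(\Phi(1,y))$, and the path spells a word for $p$ of cost $\preceq\kappa(y)$.
\end{proof}

\section{Conjugators in the Torelli Group}

We begin by comparing cost with word length in $\T$. A theorem of Lubotzky, Mozes and Raghunathan \cite{LMR} says that, for $l\geq2$, a matrix of norm $N$ in $\Sp_{2l}(\Z)$ has word length $O(1+\log N)$.

\begin{lemma}
For $f\in\T$ we have $\kappa(f)\preceq|f|_\T$ and $|f|_\T\preceq\kappa(f)$.
\end{lemma}

\begin{proof}
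Replace each letter of a word in the generators of $\T$ by a fixed word in the generators of $\M$. The prefixes of the result have bounded norm, which proves the first inequality.

Next we recall why
\begin{equation}\label{exp}
|t|_\T\leq e^{O(|t|)}\qquad\text{for all }t\in\T.
\end{equation}
The deduction is due to Broaddus, Farb and Putman \cite{BFP}. Take a finite presentation of $\Sp_{2g}(\Z)$ on the images of the generators of $\M$. As $g\geq3$, its Dehn function is quadratic \cite{LY}. It follows that a van Kampen diagram of minimal area and perimeter $\ell$ has diameter $O(\ell)$ \cite{P}. Hence $t$ is a product of $O(|t|^2)$ conjugates of relators and their inverses by words of length $O(|t|)$. The relators represent finitely many elements of $\T$, and conjugation by a generator of $\M$ multiplies $|\cdot|_\T$ by at most a constant. This proves \eqref{exp}.

Now let $s_1\cdots s_\ell$ be a word of least cost for $f$. By \cite{LMR}, there are $t_i\in\M$ with $\rho(t_i)=\rho(s_1\cdots s_i)$ and $|t_i|=O(\log\kappa(f))$, and we can take $t_0=t_\ell=1$. Then $f$ is the product of the $\ell$ elements $t_{i-1}s_it_i^{-1}\in\T$. By \eqref{exp}, each has length $\preceq\kappa(f)$ in $\T$.
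\end{proof}

Our first objective is a conjugator of small cost in $\M$. Let $1\neq h\in\T$. Ivanov \cite[Corollary 1.8]{I} proved that a mapping class acting trivially on $H_1(S;\Z/3)$ is pure, so we can write
\begin{equation}\label{pure}
h=h_1\cdots h_r\prod_{\gamma\in\sigma}D_\gamma^{e_\gamma}.
\end{equation}
Here $\sigma$ is a multicurve, $P_1,\dots,P_r$ are distinct components of its complement, and $h_i\in\M(P_i)$ is pseudo-Anosov on $P_i$. Counting Euler characteristic gives $r\leq 2g-2$. After discarding curves, we may assume that each $\gamma\in\sigma$ either lies in some $\partial P_i$ or has $e_\gamma\neq0$.

Let $R$ be the region made of the annuli about the curves of $\sigma$, together with the complementary components that are neither pairs of pants nor among the $P_i$. Then $\partial R=\sigma$, and the domains outside $R$ are the $P_i$ and the domains nested in them. The group
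\[
\A=\langle\,\M(R),h_1,\dots,h_r\,\rangle
\]
centralizes $h$. Multiplying $h_i$ by twists about curves of $\partial P_i$, and adjusting the $e_\gamma$ to compensate, changes neither $R$ nor $\A$.

\begin{theorem}
Let $f,h\in\T$ be nontrivial, let $n=|f|_\T+|h|_\T$, and suppose $wfw^{-1}=h$ with $w\in\M$. With notation as above, there are $y\in\M$ and $z\in\A$ such that
\begin{itemize}
\item[\rm(i)] $\kappa(y)\preceq n$, and $y$ is $E_0$-adapted to $\sigma$ for a constant $E_0$;
\item[\rm(ii)] $\kappa(zw)\preceq n$;
\item[\rm(iii)] $\kappa(y^{-1}h_iy)\preceq n$ for each $i$, once $h_i$ is multiplied by suitable twists about curves of $\partial P_i$.
\end{itemize}
\end{theorem}

\begin{proof}
We align axes in curve graphs, an idea that Masur and Minsky \cite[Section 7]{MM2} used for pseudo-Anosov classes.

Let $P=P_i$, and pick vertices $u\in\pi_P(1)$ and $v\in\pi_P(w)$. Both $d(1,h)$ and $d(w,hw)=|f|$ are $O(n)$. By (F1) and (F6), the distance between terms $j$ and $l$ of either orbit $(h^ju)$ or $(h^jv)$ lies between $|j-l|/B$ and $O(n)|j-l|$. The constant in the Morse lemma is polynomial in the quasi-geodesic constants \cite{GS}. So there is $L$, with $1\leq L\preceq n$, such that every finite stretch of either orbit is within Hausdorff distance $L$ of any geodesic joining its ends.

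Consider the quadrilateral on $h^{-t}u$, $h^tu$, $h^tv$, $h^{-t}v$. As $t\to\infty$, two of its sides keep a fixed length and recede from $u$. Thinness then shows that $u$ is within $O(L)$ of $h^{m_i}v$ for some integer $m_i$. Do this for every $i$, and put
\[
w_1=h_1^{m_1}\cdots h_r^{m_r}w.
\]
Then $w_1fw_1^{-1}=h$, and $d_{P_i}(1,w_1)=O(L)$ for all $i$.

Let $N=\lceil C_1L\rceil$, where $C_1$ is a sufficiently large constant, and define
\[
y=m(h^{-N},1,h^N),\qquad x_\pm=h^{\pm N}w_1=w_1f^{\pm N}.
\]
Since $y\in\Hull(1,h^N)$, Theorem~2.1 and Lemma~3.1 give $\kappa(y)\preceq Nn\preceq n$. We claim that
\begin{equation}\label{claim}
\pi_Z(y)\text{ is near }[x_-,x_+]_Z\text{ for every domain $Z$ not inside $R$.}
\end{equation}
There are three possibilities for $Z$.

\medskip\noindent
\textbf{Case 1}\quad $Z$ is cut by $\sigma$.

Then $Z$ is cut by $\partial Y$, where $Y$ is either some $P_i$ or the annulus about a curve $\gamma\in\sigma$ lying in no $\partial P_i$. In the latter event $e_\gamma\neq0$, and $Y$ is outside a region supporting $hD_\gamma^{-e_\gamma}$. Either way, (F6) gives $d_Y(x,h^jx)>B$ for all $x$ and all $|j|\geq N$. By (F3), $\pi_Z(\partial Y)$ is near all three sides of the triangle on $h^{-N},1,h^N$, and hence near $\pi_Z(y)$. This completes the proof of (i). By (F3) again, $\pi_Z(\partial Y)$ is near $[x_-,x_+]_Z$, which gives \eqref{claim}.

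\medskip\noindent
\textbf{Case 2}\quad $Z=P$, where $P$ is one of the $P_i$.

The vertex $u$ is within $O(L)$ of $[h^{-N},h^N]_P$, so $\pi_P(y)$ is within $O(L)$ of $u$. The sides $[h^{\pm N},x_\pm]_P$ lie within $O(L)$ of $h^{\pm N}u$, so their distance from $\pi_P(y)$ is at least $N/B-O(L)$. But $\pi_P(y)$ is near the side $[h^{-N},h^N]_P$ of the quadrilateral on $h^{-N},h^N,x_+,x_-$. For large $C_1$, it must therefore be near the opposite side $[x_-,x_+]_P$.

\medskip\noindent
\textbf{Case 3}\quad $Z$ is nested in $P=P_i$.

If $d_Z(h^N,x_+)\leq B$ and $d_Z(h^{-N},x_-)\leq B$, then \eqref{claim} follows from $y\in\Hull(h^{-N},h^N)$. Otherwise we may suppose, by symmetry, that $d_Z(h^N,x_+)>B$. By (F3), $\pi_P(\partial Z)$ is within $O(L)$ of $h^Nu$. On the other hand, $[x_-,y]_P$ lies within $O(L)$ of $\{h^ju:-N\leq j\leq0\}$, a set at distance at least $N/B$ from $h^Nu$. For large $C_1$, (F3) now forces $d_Z(x_-,y)\leq B$. This proves \eqref{claim}.

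\medskip
Let $y'=m(x_-,x_+,y)$. By \eqref{claim}, $d_Z(y,y')$ is bounded for all $Z$ not inside $R$. In view of (i), Lemma~2.1 gives $y=ay'e$ with $a\in\M(R)$ and $|e|$ bounded. The element $q=w_1^{-1}y'$ lies in $\Hull(f^{-N},f^N)$. By Theorem~2.1 and Lemma~3.1, $\kappa(f^Nq)\preceq\kappa(f^{2N})\preceq n$, and so $\kappa(q)\preceq n$. Since $aw_1=ye^{-1}q^{-1}$, statement (ii) follows from \eqref{cost} with $z=ah_1^{m_1}\cdots h_r^{m_r}$.

For (iii), use (F6) to multiply $h_i$ by twists so that $d_Z(y,h_iy)$ is bounded for the annuli $Z$ about $\partial P_i$. It is also bounded for $Z$ outside $P_i$, by (F6). If $\partial P_i$ cuts $Z$, then by (i) both $\pi_Z(y)$ and $\pi_Z(h_iy)$ are near $\pi_Z(\partial P_i)$. Any remaining $Z$ equals $P_i$ or is nested in it, and then
\[
d_Z(h_iy,hy)=d_{h_i^{-1}Z}(y,h_i^{-1}hy)
\]
is bounded by (F6) and \eqref{pure}. Hence $h_iy\in\Hull_E(y,hy)$ for a constant $E$. Theorem~2.1 gives $\kappa(y^{-1}h_iy)\preceq\kappa(y^{-1}hy)\preceq n$.
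\end{proof}

The conjugacy problem in $\M$ was solved by Hemion \cite{H}. Masur and Minsky \cite{MM2} found conjugators of linear length for pseudo-Anosov classes, and Tao \cite{T} did so in general; see \cite{BRS} for a survey of conjugator length. Such results do not pass to subgroups: Bridson \cite{Br} constructed finitely presented subgroups of mapping class groups with unsolvable conjugacy problem. The earlier results for $\T$ that we know of concern special elements. Johnson \cite{J80} classified separating twists and bounding pair maps up to conjugacy in $\T$, and Church \cite{Ch} classified separating twists up to conjugacy in $\J_2$.

\medskip\noindent
\textbf{Remark}\quad If lengths are measured in $\M$, then conjugators in $\T$ satisfy no polynomial bound. Let $\gamma$ be nonseparating, and let $\alpha,\beta$ be separating curves of $S$ that fill the complement of $\gamma$. Then $f=D_\alpha D_\beta^{-1}\in\T$ is pseudo-Anosov on that complement, and $\langle f,D_\gamma\rangle$ has finite index in the centralizer of $f$ (see \cite{FM,I}). So $\langle f\rangle$ has finite index in the centralizer of $f$ in $\T$.

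By \cite{LMR}, choose $w_m$ with $\rho(w_m)=\rho(D_\gamma)^{2^m}$ and $|w_m|=O(m)$. The element $w_mfw_m^{-1}$ has length $O(m)$ in $\M$, and is conjugate to $f$ by $w_mD_\gamma^{-2^m}\in\T$. Every conjugator in $\T$ has the form $w_mD_\gamma^{-2^m}f^je$, with $e$ in a fixed finite set. Suppose one has length $\ell$ in $\M$. Projection to the complement of $\gamma$ gives $|j|=O(\ell+m)$, whence $|D_\gamma^{2^m}|=O(\ell+m)$. Projection to the annulus about $\gamma$ then gives $2^m=O(\ell+m)$.

\medskip
It remains to move the conjugator $zw$ of Theorem~3.1 back into $\T$, or into $\J_k$, at small cost. This takes two lemmas. Bounds like the first appear in \cite{MMNV}; we include a short proof. Recall that every subgroup of a finitely generated nilpotent group is finitely generated and at most polynomially distorted \cite{O}.

\begin{lemma}
Fix a finitely generated nilpotent group $Q$ with a word metric, and an integer $r$. Suppose that $x,y_1,\dots,y_r\in Q$ have length at most $L$, and that $x\in H=\langle y_1,\dots,y_r\rangle$. Then $x$ is a word of length $\preceq L$ in the $y_i^{\pm1}$.
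\end{lemma}

\begin{proof}
We induct on the length of a subnormal series for $Q$ with cyclic factors, the trivial group being immediate. Let $Q'$ be the next term of the series. By B\'ezout's identity, some word $y$ of length $\preceq L$ in the $y_i^{\pm1}$ generates the image of $H$ in $Q/Q'$. Let $e$ be the order of that image if it is finite, and let $e=0$ otherwise. In either case $e$ is bounded.

Choose integers $s,s_i$ of size $\preceq L$ such that $x'=xy^{-s}$ and $y_i'=y_iy^{-s_i}$ lie in $Q'$. Let $H'$ be generated by $y^e$, the $y_i'$, and the iterated commutators $[y_i',y,\dots,y]$ of weight at most the nilpotency class of $Q$. Then $y$ normalizes $H'$, so $H=H'\langle y\rangle$ and $H\cap Q'=H'$. The listed generators are bounded in number, and each is a word of length $\preceq L$ in the $y_i^{\pm1}$. By polynomial distortion, they and $x'$ have length $\preceq L$ in $Q'$. The inductive hypothesis, applied to $x'\in H'$, finishes the proof.
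\end{proof}

Given a multicurve $\sigma$, let $W\subset H_1(S;\Q)$ be its span, and let $\U_\sigma\leq\M$ be the group of classes acting trivially on both $W$ and $W^\perp/W$. There is a natural splitting
\begin{equation}\label{split}
W^\perp/W=\bigoplus_Y H_1(\widehat Y;\Q),
\end{equation}
where $Y$ runs over the components of the complement of $\sigma$, and $\widehat Y$ is $Y$ with its boundary capped by discs. The group $\M(Y)$ acts trivially on $W$ and on the summands other than its own, and twists about curves of $\sigma$ lie in $\U_\sigma$. In \eqref{pure}, the factor $h_i$ acts on $H_1(\widehat P_i;\Q)$ just as $h$ does. Hence $h_i\in\U_\sigma$.

\begin{lemma}
Fix $k\geq1$, a multicurve $\sigma$, and a region $R$ made of the annuli about $\sigma$ and some components of the complement of $\sigma$. Let $u_1,\dots,u_r\in\U_\sigma$ commute with $\M(R)$, where $r\leq 2g-2$, and let $\A=\langle\M(R),u_1,\dots,u_r\rangle$. Suppose that $x\in\A\J_k$, and that $x$ and the $u_i$ have cost at most $L$. Then some $z\in\A$ satisfies $z\J_k=x\J_k$ and $\kappa(z)\preceq L$.
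\end{lemma}

\begin{proof}
Write $\U=\U_\sigma$. We need three observations.

(i)\quad \emph{The group $\U$ is finitely generated, and on it word length and cost bound each other polynomially.} In a suitable integral basis, $\rho(\U)$ consists of upper unitriangular matrices. So it is finitely generated, and on it word length and matrix norm bound each other polynomially. Generate $\U$ by the generators of $\T$ together with lifts of generators of $\rho(\U)$. The prefixes of a word of length $\ell$ in these have norm $\preceq\ell$, so $\kappa(u)\preceq|u|_\U$. Conversely, given $u\in\U$, there is $u'\in\U$ with $\rho(u')=\rho(u)$ and $|u'|_\U\preceq\|u\|$. Then $u'^{-1}u\in\T$ has cost $\preceq\kappa(u)$, and Lemma~3.1 gives $|u|_\U\preceq\kappa(u)$.

(ii)\quad \emph{The group $\U/\J_k$ is nilpotent.} The group $\U$ acts trivially on the factors of a finite filtration of $H_1(S;\Z)$. The same is then true of every tensor power of $H_1(S;\Z)$, and so of each factor of the lower central series of $\pi_1(S)$. Thus the automorphisms of the $k$-step nilpotent quotient that represent elements of $\U$ all act trivially on the factors of one finite normal series. By Kaloujnine's theorem they form a nilpotent group, and $\U/\J_k$ is a quotient of it.

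(iii)\quad \emph{Some $b\in\M(R)$ with $\kappa(b)\preceq L$ acts on $W^\perp/W$ as $x$ does.} We treat the summands of \eqref{split} one at a time. Let $Y$ be a component of $R$ of genus $l\geq1$. On its summand, $x$ acts by a matrix in $\Sp_{2l}(\Z)$ of norm $O(L)$. Fix finitely many Dehn twists in $Y$ whose images generate $\Sp_{2l}(\Z)$; for $l=1$, use two curves meeting once. If $l\geq2$, then by \cite{LMR} the matrix is the image of a word of length $O(\log L)$ in these twists, and such a word has cost $\preceq L$. If $l=1$, the Euclidean algorithm gives a product of powers of the two twists whose exponents $m_j$ satisfy $\prod_j(|m_j|+2)\preceq L$. The $m$th power of a fixed twist has cost $O(|m|+1)$, so by \eqref{cost} this product also has cost $\preceq L$.

\smallskip
Now write $x\J_k=au\J_k$, with $a\in\M(R)$ and $u\in\langle u_1,\dots,u_r\rangle$. By (iii), $b^{-1}a\in\M(R)\cap\U$. By (i) and (ii), the image of $\M(R)\cap\U$ in $\U/\J_k$ is generated by the image of a finite set $F\subset\M(R)\cap\U$, which depends only on $R$ and $k$. The image of $b^{-1}x$ lies in the subgroup generated by the images of $F$ and the $u_i$. By (i), all of these elements have length $\preceq L$ in $\U$. Lemma~3.2 gives a word $v$ of length $\preceq L$ in $F\cup\{u_1,\dots,u_r\}$ with $v\J_k=b^{-1}x\J_k$. Then $|v|_\U\preceq L$, so $\kappa(v)\preceq L$ by (i). Take $z=bv$.
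\end{proof}

\begin{theorem}
Let $g\geq3$ and $k\geq1$. There is a constant $C$ with the following property. If $f,h\in\T$ are conjugate by an element of $\J_k$, then $h=cfc^{-1}$ for some $c\in\J_k$ with
\[
|c|_\T\leq\bigl(|f|_\T+|h|_\T+2\bigr)^C.
\]
In particular, the conjugator length function of the Torelli group is bounded by a polynomial.
\end{theorem}

\begin{proof}
We may assume $h\neq1$. Let $n=|f|_\T+|h|_\T$, and let $w\in\J_k$ satisfy $wfw^{-1}=h$. Take $\sigma$, $R$, $\A$, $y$, $z$ and the $h_i$ as in Theorem~3.1, and put $x=zw$. Then $x\in\A\J_k$, and $xfx^{-1}=h$ because $\A$ centralizes $h$.

The identity is $E_0$-adapted to $y^{-1}\sigma$. By (F7), the pair $(y^{-1}\sigma,y^{-1}R)$ belongs to a finite list independent of $f$ and $h$. Lemma~3.3 therefore applies to this pair with uniform constants. We apply it to the elements $y^{-1}h_iy\in\U_{y^{-1}\sigma}$ and to $y^{-1}xy$, all of which have cost $\preceq n$ by Theorem~3.1. Conjugating back by $y$, we obtain $z'\in\A$ with $z'\J_k=x\J_k$ and $\kappa(z')\preceq n$.

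Put $c=z'^{-1}x$. Then $c\in\J_k$, $cfc^{-1}=h$, and $\kappa(c)\preceq n$. By Lemma~3.1, $|c|_\T\preceq n$.
\end{proof}

\begin{corollary}
Fix $g\geq3$ and $k\geq1$. The problem of deciding whether two words in the generators of $\T$ represent elements conjugate by $\J_k$ lies in $\mathrm{NP}$. In particular, the conjugacy problem is solvable in the Torelli group, in the Johnson kernel, and in every term of the Johnson filtration.
\end{corollary}

\begin{proof}
A word for the element $c$ of Theorem~3.2 is a certificate of polynomial length. The equation $cfc^{-1}=h$ can be checked in polynomial time because $\M$ is automatic \cite{Mo}. The condition $c\in\J_k$ is an instance of the word problem in the finitely generated nilpotent group $\T/\J_k$. That group is linear over $\Z$, so this check also takes polynomial time.
\end{proof}

\noindent
\textbf{Remark}\quad The proof gives no explicit value of $C$, and it does not decide whether the conjugator length function of $\T$ is linear.

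\end{document}
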